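\documentclass[oneside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sh}{^{\sharp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}

\title{Convex sets with many integral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every properly convex open subset of the projective sphere $\Sph^d$ is a limit of convex sets on which a subgroup of $\SL_{d+1}(\Z)$ acts with finite covolume. For $d=2$ and $d=3$, the actions can be chosen cocompact, the convex sets strictly convex and the groups Zariski dense.

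So the cones which define Tsuchihashi cusp singularities of dimension $3$ or $4$ are dense among all sharp convex cones. This answers, in those two dimensions, a question of Ishida on the abundance of such singularities.
\end{abstract}

\maketitle

\section*{Introduction}

\subsubsection*{General framework}

Let $\Sph^d$ be the sphere of half-lines of $\R^{d+1}$, with $d\geqslant 2$. A properly convex open set $\Om\subset\Sph^d$ carries a Hilbert distance and a measure $\mu_\Om$, both invariant under the linear maps which preserve $\Om$. A discrete subgroup $\G$ of $\SL_{d+1}(\R)$ preserving $\Om$ \emph{divides} $\Om$ when $\Om/\G$ is compact. It \emph{quasi-divides} $\Om$ when $\Om/\G$ has finite volume.

We are interested in the case $\G\subset\SL_{d+1}(\Z)$. Such groups cannot be deformed continuously, so the usual way of producing convex sets is not available. There are two reasons to look for them. First, when they are Zariski dense they are thin subgroups of $\SL_{d+1}(\Z)$. Second, Tsuchihashi \cite{Ts83} attaches an isolated complex singularity of dimension $d+1$ to every torsion-free subgroup of $\SL_{d+1}(\Z)$ dividing a convex set. These \emph{cusp singularities} generalize the cusps of Hilbert modular varieties.

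Arithmetic groups give examples for which $\Om$ is homogeneous. The first other examples are due to Kac and Vinberg \cite{KV}. Ishida \cite[Introduction]{Is} points out that non-arithmetic examples are hard to find, and leaves open whether there are many cusp singularities in general dimension.

\subsubsection*{Precise framework}

We fix the lattice $\Z^{d+1}$ and ask which shapes $\Om$ can take. It turns out that every shape can be approximated.

\begin{main}\label{A}
Let $d\geqslant2$, let $U\subset\Sph^d$ be a properly convex open set and let $E\subset U$ be compact. There exists a properly convex open set $\Om$, with $E\subset\Om\subset U$, which is quasi-divided by a torsion-free subgroup $\G$ of $\SL_{d+1}(\Z)$.
\end{main}

\begin{main}\label{B}
If $d=2$ or $d=3$, one can require in addition that:
\begin{itemize}
\item the group $\G$ divides $\Om$,
\item the convex set $\Om$ is strictly convex,
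\item the group $\G$ is Zariski dense in $\SL_{d+1}(\R)$.
\end{itemize}
\end{main}

Tsuchihashi views the boundary of the convex hull of the integer points of the cone above $\Om$ as a periodic continued fraction in higher dimension. The next statement shows that there is no restriction on its facets.

\begin{main}\label{C}
Let $P\subset\R^3$ be a $3$-dimensional polytope with integer vertices. There exists a cone $C\subset\R^4$, above a convex set divided by a Zariski dense torsion-free subgroup of $\SL_4(\Z)$, such that $P\times\{1\}$ is a facet of the convex hull of $C\cap\Z^4$.
\end{main}

Theorems \ref{B} and \ref{C} answer Ishida's question only for singularities of dimension at most $4$. For $d\geqslant4$ we obtain finite covolume and not cocompactness, so the question remains open there. The reason is Meyer's theorem: an indefinite integral quadratic form in five or more variables represents zero.

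Here is the idea of the proof. A polytope $\{\alpha_i\leqslant0\}$ is approximated by the set where the function
$$Q+\sum_i\max(\alpha_i,0)^2$$
is negative, for a Lorentzian form $Q$ and large linear forms $\alpha_i$. This function is $\mathcal C^1$ and piecewise quadratic. We describe its germs by rules which involve only determinants and congruences modulo a large integer $q$. These rules are invariant under a congruence subgroup, and they continue every germ in a unique way. The maximal continuation is defined on a convex cone, and its stabilizer is the group we want.

\subsubsection*{Other works on the subject}

The non-homogeneous integral divisible convex sets that we know from the literature have dimension at most $4$. They come from explicit constructions, mostly with reflection groups. See \cite{KV,Ts83,LRT} for $d=2$ and \cite{CC,Is,Ts18,ADLM} for $d=3$ or $4$. The closest result to Theorem \ref{B} is due to D.~H.~Lee \cite{Lee}: one closed hyperbolic $3$-manifold group has infinitely many Zariski dense copies in $\SL_4(\Z)$ which are pairwise non-commensurable up to conjugacy.

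With a single linear form $\alpha_1$, our construction is a hybrid in the sense of Gromov and Piatetski-Shapiro \cite{GPS}, realized through the bending of Johnson and Millson \cite{JM}. Bending was used by Marquis \cite{Ma} to build quasi-divisible convex sets in all dimensions, and by Ballas and Long \cite{BL} to build thin subgroups of lattices of unitary type. Bending along hypersurfaces which meet, in orthogonal or dihedral position, appears in \cite{Ka,Bo,BV}. In this text the hypersurfaces meet at arbitrary angles, which is what allows us to prescribe $\Om$. The use of congruences to control their intersections goes back to Millson \cite{Mi}. The proof of convexity adapts an argument of Koszul \cite{Ko}.

\subsubsection*{Plan of the article}

Section \ref{s1} gathers the known facts we need. Section \ref{s2} defines the quadratic forms and their walls. Section \ref{s3} contains the local lemmas, and Section \ref{s4} builds the convex sets. Section \ref{s5} studies the quotients. Section \ref{s6} studies the shape of the convex sets and proves the three theorems.

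\section{Preliminaries}\label{s1}

\subsection{Hilbert geometry}

We write $V=\R^{d+1}$. An open convex cone of $V$ is \emph{sharp} if it contains no affine line. The \emph{properly convex} open subsets of $\Sph^d$ are the images of the sharp cones. The measure $\mu_\Om$ is the Busemann measure of the Hilbert metric. If $\Om'\subset\Om$, then $\mu_\Om\leqslant\mu_{\Om'}$ on $\Om'$.

\begin{theorem}[Benz\'ecri \cite{Bz}, Benoist \cite{Be1,Be2}]\label{divisible}
Let $\G$ divide a properly convex open set $\Om$.
\begin{enumerate}
\item If $\Om$ is not strictly convex, then some plane section of $\Om$ is a triangle.
\item If $\Om$ is strictly convex, then $\partial\Om$ is $\mathcal C^1$. Consequently, the Hilbert distance between two rays with the same endpoint has infimum $0$.
\item If $\Om$ is strictly convex and is not an ellipsoid, then $\G$ is Zariski dense in $\SL_{d+1}(\R)$.
\end{enumerate}
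\end{theorem}

\subsection{Lorentzian forms}

We identify a quadratic form $Q$ on $V$ with its symmetric matrix and with its bilinear form. The adjugate matrix $Q\sh$ is a quadratic form on $V^*$, equal to $(\det Q)\,Q^{-1}$ when $Q$ is non-degenerate. In that case, for $\beta,\beta'\in V^*$ and $s\in\R$, expanding $\det(Q+s\beta^2+s'\beta'^2)$ gives
\begin{align}
\det(Q+s\beta^2)&=\det Q+s\,Q\sh(\beta),\label{det}\\
(Q+s\beta^2)\sh(\beta')&=Q\sh(\beta')+s\,\frac{Q\sh(\beta)\,Q\sh(\beta')-Q\sh(\beta,\beta')^2}{\det Q}.\label{adj}
\end{align}

The form $Q$ is \emph{Lorentzian} if it has $d$ positive eigenvalues and one negative eigenvalue. Then $\sqrt{-Q}$ is concave on each component of the \emph{negative cone} $\{Q<0\}$. The kernel of $\beta\neq0$ meets the negative cone if and only if $Q^{-1}(\beta)>0$, and $Q$ then has signature $(d-1,1)$ on $\ker\beta$. If $Q(y)<0$ and $\beta(y)=0$, the Cauchy--Schwarz inequality on $y^\perp$ gives
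\begin{equation}\label{cs}
\beta(v)^2\leqslant Q^{-1}(\beta)\Big(Q(v)+\frac{Q(y,v)^2}{|Q(y)|}\Big)\qquad\text{for all }v\in V.
\end{equation}

A point $x$ of the negative cone defines a Euclidean norm on $V$:
\begin{equation}\label{norm}
\|v\|_{Q,x}^2=\frac{Q(v)}{|Q(x)|}+\frac{2\,Q(x,v)^2}{Q(x)^2}=-\frac{d^2}{dt^2}\Big|_{t=0}\log\sqrt{-Q(x+tv)}.
\end{equation}
If $Q(x)=-1$, then $Q=\mathrm{diag}(-1,1,\dots,1)$ in any orthonormal basis starting with $x$, and the dual norm is given by $\|\beta\|^2=Q^{-1}(\beta)+2\beta(x)^2$.

\subsection{Integral forms}

A form is \emph{integral} if its matrix has integer entries. We denote by $\G(q)$ the principal congruence subgroup of level $q$ of $\SL_{d+1}(\Z)$. It is torsion-free for $q\geqslant3$.

\begin{theorem}[Hermite, Siegel; see \cite{BHC}]\label{siegel}
The integral Lorentzian forms with a given determinant fall into finitely many $\G(q)$-orbits. The stabilizer in $\G(q)$ of such a form $Q$ acts on the hyperboloid $\{Q=-1\}$ with finite hyperbolic covolume. The action is cocompact if $Q$ vanishes at no non-zero integer vector.
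\end{theorem}

\section{The setting}\label{s2}

\subsection{The model}

A \emph{model} consists of an integral Lorentzian form $Q_\varnothing$ and integral linear forms $\alpha_1,\dots,\alpha_m$, with $m\geqslant1$, such that the forms
$$Q_I=Q_\varnothing+\sum_{i\in I}\alpha_i^2,\qquad I\subset\{1,\dots,m\},$$
are pairwise distinct. Since $Q_I\geqslant Q_\varnothing$, each $Q_I$ is positive definite on a hyperplane. So $Q_I$ is Lorentzian as soon as it takes a negative value. Let $\mathcal I$ be the set of $I$ for which this happens.

We fix a model until the end of Subsection \ref{strict}. We choose $A\geqslant1$ and $D\geqslant 1$ such that $Q_I^{-1}(\alpha_i)\leqslant A$ and $|\det Q_I|\leqslant D$ for all $I\in\mathcal I$ and all $i$. We set
$$K=1+4mA,\qquad r=\frac1{10\sqrt{mA}}.$$
Finally, we fix an integer $q$ so large that:
\begin{itemize}
\item the forms $Q_I$ are pairwise distinct modulo $q$,
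\item $|Q_I\sh(\alpha_i,\alpha_j)|<q/2$ for all $I,i,j$,
\item $9ADK^{d+2}<q/2$.
\end{itemize}

\subsection{Types, walls and flips}

\begin{de}
Let $I\in\mathcal I$. A form $Q$ has \emph{type} $I$ if it is integral and Lorentzian, and
$$Q\equiv Q_I \pmod q,\qquad \det Q=\det Q_I.$$
A \emph{wall of colour $i$} of such a form is an integral linear form $\beta$ such that
$$\beta\equiv\alpha_i\pmod q,\qquad Q\sh(\beta)=Q_I\sh(\alpha_i),\qquad Q^{-1}(\beta)>0.$$
The \emph{flip} of $Q$ along $\beta$ is the form $Q+\eps(I,i)\,\beta^2$, where $\eps(I,i)=1$ if $i\notin I$ and $\eps(I,i)=-1$ if $i\in I$.
\end{de}

By the first condition on $q$, a form has at most one type and a wall has only one colour. The group $\G(q)$ preserves types, walls, colours and flips. Every wall satisfies $Q^{-1}(\beta)\leqslant A$. So, by \eqref{cs}, the kernels of the walls of $Q$ form a locally finite family in the negative cone.

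\section{The lemmas}\label{s3}

\subsection{What a flip does to the walls}

\begin{lemma}\label{flip}
Let $Q$ have type $I$, let $\beta$ be a wall of $Q$ of colour $i$, and let $Q'$ be the flip of $Q$ along $\beta$.
\begin{enumerate}
\item The form $Q'$ has type $I'=I\triangle\{i\}$. It has $\beta$ as a wall, and its flip along $\beta$ is $Q$.
\item Let $\beta'$ be a wall of $Q$ of colour $j$, with $|Q\sh(\beta,\beta')|<q/2$. Then $Q\sh(\beta,\beta')=Q_I\sh(\alpha_i,\alpha_j)$. If moreover $\ker\beta'$ meets the negative cone of $Q'$, then $\beta'$ is a wall of $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q_{I'}=Q_I+\eps(I,i)\alpha_i^2$. Hence $Q'\equiv Q_{I'}$ modulo $q$, and $\det Q'=\det Q_{I'}$ by \eqref{det}. Since $Q_I^{-1}(\alpha_i)=Q^{-1}(\beta)>0$, the form $Q_I$ takes a negative value on $\ker\alpha_i$. So does $Q_{I'}$. Thus $I'\in\mathcal I$ and $\det Q'<0$. On $\ker\beta$, the form $Q'$ equals $Q$ and has signature $(d-1,1)$. Therefore $Q'$ is Lorentzian. By \eqref{adj},
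$$(Q')\sh(\beta)=Q\sh(\beta)=Q_I\sh(\alpha_i)=Q_{I'}\sh(\alpha_i).$$
This proves the first point.

The integers $Q\sh(\beta,\beta')$ and $Q_I\sh(\alpha_i,\alpha_j)$ are congruent modulo $q$ and have absolute value less than $q/2$. So they are equal. Formula \eqref{adj}, applied to $(Q,\beta,\beta')$ and to $(Q_I,\alpha_i,\alpha_j)$, now gives $(Q')\sh(\beta')=Q_{I'}\sh(\alpha_j)$.
\end{proof}

When $Q$ has a type and $Q(x)<0$, we denote by $W(Q,x)$ the set of walls of $Q$ which vanish at $x$.

\begin{lemma}\label{point}
The set $W(Q,x)$ contains at most one wall of each colour. If $Q'$ is the flip of $Q$ along an element of $W(Q,x)$, then $W(Q',x)=W(Q,x)$.
\end{lemma}

\begin{proof}
The form $Q^{-1}$ is positive definite on the annihilator of $x$. So any $\beta,\beta'\in W(Q,x)$ satisfy $|Q\sh(\beta,\beta')|\leqslant AD$, and Lemma \ref{flip} applies to them. If they have the same colour, it gives $Q\sh(\beta-\beta')=0$, hence $\beta=\beta'$. Since $Q'(x)=Q(x)<0$, it also gives $W(Q,x)\subset W(Q',x)$. The other inclusion follows by symmetry.
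\end{proof}

\subsection{The germs}

We write $u_+=\max(u,0)$, and we fix $k\in\{0,\dots,m\}$. The convex sets of the main theorems correspond to $k=m$. The other values of $k$ are used only for an induction in Subsection \ref{strict}.

\begin{de}
A \emph{$k$-germ} at $x\in V$ is the germ at $x$ of a function
\begin{equation}\label{germ}
Q+\sum_\beta\eps(I,i_\beta)\,(s_\beta\beta)_+^2 .
\end{equation}
Here $Q$ has type $I$ and $Q(x)<0$. The sum runs over \emph{all} $\beta\in W(Q,x)$ whose colour $i_\beta$ is at most $k$, and the signs $s_\beta=\pm1$ are arbitrary. We call $Q$ a \emph{base} of the germ.
\end{de}

A $k$-germ is negative, $\mathcal C^1$ and homogeneous of degree $2$. For $\eps,s=\pm1$ we have
$$Q+\eps\,(s\beta)_+^2=(Q+\eps\beta^2)-\eps\,(-s\beta)_+^2 .$$
So, by Lemma \ref{point}, we may flip the base along any wall which appears in \eqref{germ}, provided we change the corresponding sign. In particular, for any $y\in V$ we can choose the base so that $s_\beta\beta(y)\leqslant0$ for all these walls.

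\begin{lemma}[Uniqueness]\label{unique}
Suppose two functions define $k$-germs at $x$, and have the same germ at points arbitrarily close to $x$. Then they have the same germ at $x$.
\end{lemma}

\begin{proof}
We may assume that both functions are given by formulas \eqref{germ}. They agree near some point $y$ at which none of the walls of the two formulas vanishes. Choose both bases so that $s_\beta\beta(y)<0$ for all these walls. Near $y$ each function equals its base, so the two bases coincide. Hence the two sums run over the same walls. The signs are the same too, since they are determined by $y$.
\end{proof}

\subsection{Extension to a ball of uniform size}

The next lemma is the main step. When $d\geqslant4$, the number of walls which meet the ball in its statement need not be bounded. We will see that their contributions almost cancel.

\begin{lemma}[Extension]\label{extend}
Every $k$-germ at $x$ with base $Q$ extends to a function on the ball
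$$B=\{y\in V\mid\|y-x\|_{Q,x}<r\}$$
whose germ at every point of $B$ is a $k$-germ.
\end{lemma}

\begin{proof}
By homogeneity we may assume $Q(x)=-1$. Let $I$ be the type of $Q$. We write $\|\cdot\|$ for $\|\cdot\|_{Q,x}$ and for its dual norm. On $B$ we have $Q\leqslant-1+2r+r^2<-3/4$. We say that a wall \emph{meets} $B$ if its kernel does.

Let $\mathcal B$ be the set of walls of $Q$ of colour at most $k$ which meet $B$. For $\beta\in\mathcal B$ we have $|\beta(x)|\leqslant r\|\beta\|$, hence $\|\beta\|^2\leqslant A+2r^2\|\beta\|^2$. Therefore
\begin{equation}\label{small}
\|\beta\|^2\leqslant2A,\qquad\text{and}\qquad\beta^2\leqslant8Ar^2\ \text{ on }B.
\end{equation}
In particular $\mathcal B$ is finite.

\smallskip
\emph{Step 1: the walls of one colour are ordered.}
Fix a colour $i$. By \eqref{small} and Lemma \ref{flip}, the number $Q\sh(\beta,\beta')$ is the same for all $\beta,\beta'\in\mathcal B$ of colour $i$, distinct or not. So their differences span a totally isotropic subspace for the Lorentzian form $Q^{-1}$. They are thus multiples of a single isotropic linear form $\eta\neq0$. This form does not vanish on the negative cone, so it has constant sign on $B$. It follows that the walls of colour $i$ in $\mathcal B$ are strictly and totally ordered as functions on $B$. Moreover, for every $v\in V$, the value $\beta(v)$ is monotone along this order.

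For $\beta\in\mathcal B$, choose $s_\beta=\pm1$ with $s_\beta\beta(x)\leqslant0$. If $\beta(x)=0$, take the sign prescribed by the germ. Arrange the walls of colour $i$ in two lists: those with $s_\beta=1$ in decreasing order, and those with $s_\beta=-1$ in increasing order. Each wall of the first list is smaller than each wall of the second. So, for $y\in B$, the walls of colour $i$ with $s_\beta\beta(y)>0$ form an initial segment of one of the two lists. If $\beta$ is the $n$-th term of its list, we set $\eps_\beta=(-1)^{n-1}\eps(I,i)$.

\smallskip
\emph{Step 2: the partial sums are bounded.}
A \emph{partial sum} is a form $Q'=Q+\sum\eps_\beta\beta^2$ where, for each colour, $\beta$ runs over an initial segment of one of the two lists. Along such a segment, the sequence $\beta(v)^2$ splits into at most two monotone pieces. So its alternating sum has absolute value at most twice its maximum. By \eqref{small},
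\begin{equation}\label{partial}
|Q'(v)|\leqslant K\|v\|^2\ \text{ for all }v\in V,\qquad Q'\leqslant-\tfrac34+16mAr^2<-\tfrac12\ \text{ on }B.
\end{equation}

\smallskip
\emph{Step 3: every partial sum has a type, and has the same walls meeting $B$ as $Q$.}
Let $Q'$ be a partial sum which has a type. If a wall $\beta$ of $Q'$ vanishes at $y\in B$, then \eqref{cs}, \eqref{partial} and $\|y\|\leqslant2$ give
$$\|\beta\|^2\leqslant A(K+8K^2)\leqslant9AK^2.$$
In an orthonormal basis, each eigenvalue of $(Q')\sh$ is $|\det Q|$ times a product of $d$ eigenvalues of $Q'$. So any two walls $\beta,\beta'$ of $Q'$ which meet $B$ satisfy
\begin{equation}\label{gram}
|(Q')\sh(\beta,\beta')|\leqslant9ADK^{d+2}<q/2.
\end{equation}

We now argue by induction on the number of terms. Suppose the claim holds for $Q'$, and let $Q''=Q'+\eps_\beta\beta^2$ be a partial sum with one more term. Then $\beta$ is a wall of $Q'$. Since the signs $\eps_\beta$ alternate, $Q''$ is the flip of $Q'$ along $\beta$. So $Q''$ has a type. Both forms are negative on $B$ and satisfy \eqref{gram}. Lemma \ref{flip}, applied in both directions, shows that they have the same walls meeting $B$.

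\smallskip
\emph{Step 4: conclusion.}
Define on $B$ the function
$$F=Q+\sum_{\beta\in\mathcal B}\eps_\beta\,(s_\beta\beta)_+^2 .$$
Its germ at $x$ is the given one. Let $y\in B$, and let $Q_y$ be the partial sum over the walls with $s_\beta\beta(y)>0$. Near $y$, we have $F=Q_y+\sum\eps_\beta(s_\beta\beta)_+^2$, where the sum runs over the $\beta\in\mathcal B$ which vanish at $y$. By Step 3, these are exactly the elements of $W(Q_y,y)$ of colour at most $k$. If such a wall is the $n$-th term of its list, then $Q_y$ involves exactly $n-1$ walls of that colour. So $\eps_\beta$ is the sign required in \eqref{germ}.
\end{proof}

\section{The sheets}\label{s4}

Let $X_k$ be the set of all $k$-germs, with the usual topology on germs of functions. By Lemma \ref{extend}, the projection $p:X_k\to V$ is a local homeomorphism. By Lemma \ref{unique}, the space $X_k$ is Hausdorff. So two continuous lifts of a connected set which agree at one point agree everywhere. The group $\G(q)$ acts on $X_k$. We denote by $\ph:X_k\to(0,\infty)$ the function which sends the germ of $F$ at $x$ to $\sqrt{-F(x)}$.

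\begin{lemma}\label{segment}
Let $x_t=x+tv$, and let $(\xi_t)_{0\leqslant t<1}$ be a continuous lift of $(x_t)_{0\leqslant t<1}$ to $X_k$.
\begin{enumerate}
\item The function $t\mapsto\ph(\xi_t)$ is concave.
\item If the lift does not extend to $t=1$, then $\ph(\xi_t)\to0$ as $t\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function is $\mathcal C^1$. Away from a discrete set of times, it is locally of the form $\sqrt{-Q(x_t)}$ with $Q$ Lorentzian. This gives the first point.

For the second, put $\psi(t)=-\log\ph(\xi_t)$. Given $t$, choose a base $Q$ of $\xi_t$ which agrees with the germ on the segment just after $x_t$. The ball of Lemma \ref{extend} around $x_t$ cannot contain $x_1$, since otherwise the lift would extend. So $(1-t)\|v\|_{Q,x_t}\geqslant r$. By \eqref{norm}, we get $\psi''(t)\geqslant r^2/(1-t)^2$ away from a discrete set. Integrating twice gives $\psi(t)\to+\infty$.
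\end{proof}

\begin{propo}\label{sheet}
The map $p$ sends each connected component of $X_k$ homeomorphically onto a sharp open convex cone.
\end{propo}

\begin{proof}
Fix a germ $\xi$ at $x$. Let $C$ be the set of $y\in V$ such that the segment $[x,y]$ has a lift starting at $\xi$. This set is open and star-shaped. The endpoint of the lift defines a continuous section $e:C\to X_k$ of $p$.

We first show that $C$ is convex. Let $y,z\in C$, and let $c>0$ be the minimum of $\ph\circ e$ on $\{x,y,z\}$. For $0\leqslant s\leqslant 1$, let $T_s$ be the triangle with vertices $x$, $x+s(y-x)$ and $x+s(z-x)$. The set of $s$ with $T_s\subset C$ is an interval containing $0$, open in $[0,1]$. On such a triangle, $\ph\circ e\geqslant c$ by concavity. Suppose $T_s\subset C$ for all $s<s_0$. Then Lemma \ref{segment} shows that every segment from $x$ to a point of $T_{s_0}$ lifts. So the interval is also closed, and $T_1\subset C$.

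Next, the open connected set $e(C)$ is closed. Indeed, let $\zeta$ be in its closure and let $y=p(\zeta)$. Choose a section $e'$ through $\zeta$, over a ball $O$ centred at $y$, such that $\ph\circ e'$ has a positive lower bound. The sections $e$ and $e'$ agree at some point of the convex set $O\cap C$, hence on all of it. The segment $[x,y)$ lies in $C$, and $\ph\circ e$ does not tend to $0$ along it. So $y\in C$ and $\zeta=e(y)$. Thus $e(C)$ is the component of $\xi$.

A formula \eqref{germ} which defines a $k$-germ at $y$ also defines one at each positive multiple of $y$. So $C$ is a cone. If $C$ contained an affine line, the positive concave function $\ph\circ e$ would be constant on it. This contradicts \eqref{norm}.
\end{proof}

We call the components of $X_k$ the \emph{$k$-sheets}. We view a $k$-sheet as a pair $(C,F)$, where $F$ is a function on the cone $C$. We denote by $\Om$ the image of $C$ in $\Sph^d$, and by $\G$ the stabilizer of the sheet in $\G(q)$. For example, when $k=0$ the set $\Om$ is an ellipsoid and $\G$ is an arithmetic hyperbolic lattice.

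An element of $\G(q)$ which sends one germ of $F$ to a germ of $F$ belongs to $\G$, because it permutes the components of $X_k$. This is why $\G$ is large.

\section{Geometry of the action}\label{s5}

\subsection{Finite covolume}

\begin{propo}\label{volume}
For every $k$-sheet, the group $\G$ quasi-divides $\Om$.
\end{propo}

\begin{proof}
Let $C^\circ$ be the set of $x\in C$ at which the sum in \eqref{germ} is empty. It is an open cone of full measure in $C$. Let $\Om^\circ$ be its image in $\Om$. Near $x\in C^\circ$, the function $F$ equals a form $Q_x$ which has a type.

We normalize the points of $C^\circ$ by $F(x)=-1$. If two pairs $(Q_x,x)$ and $(Q_y,y)$ are in the same $\G(q)$-orbit, then $x$ and $y$ are in the same $\G$-orbit. So, by Theorem \ref{siegel}, the quotient $\Om^\circ/\G$ embeds in a finite union of hyperbolic manifolds of finite volume.

By Lemma \ref{extend}, the set $\Om$ contains the image $\Om'$ of the ball
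$$\{x+v\mid Q_x(x,v)=0,\ Q_x(v)<r^2\}.$$
At its centre, the Hilbert metric of $\Om'$ is $1/r$ times the hyperbolic metric of $Q_x$. Hence, at every point of $\Om^\circ$, the density of $\mu_\Om$ with respect to the hyperbolic volume is at most $r^{-d}$.
\end{proof}

\subsection{Cocompactness}

We say that the setting is \emph{anisotropic} if no form which has a type vanishes at a non-zero integer vector.

\begin{propo}\label{compact}
If the setting is anisotropic, then for every $k$-sheet the group $\G$ divides $\Om$.
\end{propo}

\begin{proof}
Let $(\xi_n)$ be a sequence of germs of $F$, at points where $F=-1$. By Theorem \ref{siegel}, after extraction there exist $g_n\in\G(q)$ and a form $Q$ such that $g_n\xi_n$ is a germ with base $Q$ at a point $x_n$, where $x_n\to x$ and $Q(x)=-1$. For large $n$ we have $W(Q,x_n)\subset W(Q,x)$, by local finiteness.

For each $\beta\in W(Q,x)$ of colour at most $k$, define a sign $s_\beta^n$. If $\beta(x_n)=0$, it is the sign of $\beta$ in $g_n\xi_n$. Otherwise, it is the sign such that $s_\beta^n\beta(x_n)<0$. After a further extraction, these signs do not depend on $n$. They define by \eqref{germ} a function whose germ at $x$ is a $k$-germ, and whose germ at $x_n$ is $g_n\xi_n$. So $(g_n\xi_n)$ converges in $X_k$.

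From some index $N$ on, this sequence lies in the component of its limit. Then $g_N^{-1}g_n\in\G$, and $g_N^{-1}g_n\xi_n$ converges in the given sheet.
\end{proof}

\section{About the convex set}\label{s6}

\subsection{Strict convexity}\label{strict}

\begin{propo}\label{strictly}
If the setting is anisotropic, then for every $k$-sheet the set $\Om$ is strictly convex.
\end{propo}

\begin{proof}
We argue by induction on $k$. The case $k=0$ is that of ellipsoids. Let $k\geqslant1$.

On a $k$-sheet or a $(k-1)$-sheet, consider the set of points $x$ such that $W(Q,x)$ contains a wall of colour $k$, where $Q$ is a base of the germ at $x$. By Lemma \ref{point} and local finiteness, this set is well defined, closed in the cone, and equal to a hyperplane near each of its points. So it is a locally finite union of pairwise disjoint hyperplane sections of the cone. We call their images in $\Sph^d$ the \emph{cuts} of the sheet. They are permuted by the stabilizer of the sheet. By Proposition \ref{compact}, two distinct cuts are therefore at positive Hilbert distance from each other.

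Let $(C,F)$ be a $k$-sheet, and suppose that $\Om$ is not strictly convex. By Theorem \ref{divisible}, some plane section $T$ of $\Om$ is an open triangle. The components of the complement of the cuts in $\Om$ are convex, and their closures cover $\Om$ in a locally finite way. So we can choose one of them, $\Delta$, such that $\overline\Delta\cap T$ has non-empty interior $G$ in $T$.

Above $\Delta$, the germs of $F$ are $(k-1)$-germs. So they belong to a $(k-1)$-sheet, whose convex set $\Om'\supset\Delta$ is strictly convex by induction. By Lemma \ref{segment}, a point of $\overline\Delta$ belongs to $\Om$ if and only if $\ph$ has a positive limit along a segment of the cone above $\Delta$ ending at a vector representing it. The same criterion holds for $\Om'$. Hence $\overline\Delta\cap\Om=\overline\Delta\cap\Om'$. Moreover, the two sheets have the same quadratic pieces above $\Delta$. So each cut of $\Om$ which bounds $\Delta$ lies in a cut of $\Om'$.

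The set $\overline G\cap\partial T$ is contained in $\partial\Om'$, so it contains no segment. Since $\overline G$ is convex, it meets each closed side of $T$ in at most one point. In particular $G\neq T$, so $T$ lies in no cut, and the cuts meet $T$ in disjoint chords. The closed convex curve $\partial G$ lies in these chords, except for at most three points. So $G$ is a triangle, whose vertices are on $\partial T$ and whose open sides lie in distinct cuts.

We have found two distinct cuts of $\Om'$ containing rays with the same endpoint. By Theorem \ref{divisible}, they are at distance $0$ in $\Om'$. This is a contradiction.
\end{proof}

\subsection{Prescribing the shape}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Choose a basis $\ell,x_1,\dots,x_d$ of the integral linear forms, with $\ell>0$ on $\overline U$. We work in the affine chart $\{\ell=1\}$. Choose a compact rational polytope $P$, with an interior point $o$, such that $E\subset P\subset U$. After replacing $U$ by a small convex neighbourhood of $P$, we may assume that no ellipsoid contains $P$ and is contained in $U$.

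\smallskip
\emph{Choice of the model.}
Write $P=\{\alpha_1\leqslant0,\dots,\alpha_m\leqslant0\}$, with non-zero integral linear forms $\alpha_i$. Put
$$Q_\varnothing=x_1^2+\dots+x_d^2-7R^2\ell^2,\qquad F_0=Q_\varnothing+\sum_{i=1}^m(\alpha_i)_+^2,$$
where $R$ is an odd integer so large that $Q_\varnothing<0$ on $P$. The function $F_0$ is convex and proper on the chart, and $F_0\leqslant0$ implies $\alpha_i\leqslant\sqrt7R$ for all $i$. So, multiplying the $\alpha_i$ by suitable large integers, we may assume that:
\begin{itemize}
\item the compact convex set $S_0=\{F_0\leqslant0\}$ is contained in $U$,
\item the numbers $Q_I(o)$ are pairwise distinct, so that we have a model,
\item each $\alpha_i$ is divisible by $4$.
\end{itemize}

Choose $\theta\in(0,1)$ such that $\theta o+(1-\theta)y\notin S_0$ for every $y\in\partial U$. Then choose $\delta>0$ such that $\delta<\theta\sqrt{-F_0(o)}$ and such that the compact convex set $S=\{F_0\leqslant-\delta^2\}$ contains $P$.

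\smallskip
\emph{Choice of $q$.}
We take for $q$ a large multiple of $8$. Let $x\in S$ and $I=\{i\mid\alpha_i(x)>0\}$. Then $Q_I(x)=F_0(x)\leqslant-\delta^2$. By \eqref{cs}, the elements of $W(Q_I,x)$ lie in a bounded subset of $V^*$ which depends neither on $x$ nor on $q$. So, for $q$ large, such an element of colour $i$ equals $\alpha_i$. Conversely, every $\alpha_i$ which vanishes at $x$ is a wall of $Q_I$. Hence the germ of $F_0$ at every point of $S$ is an $m$-germ.

Since $S$ is connected, these germs belong to a single $m$-sheet $(C,F)$. Its convex set $\Om$ contains $S$, hence $P$ and $E$. By Proposition \ref{volume}, the torsion-free group $\G\subset\G(q)$ quasi-divides $\Om$.

\smallskip
\emph{The inclusion $\Om\subset U$.}
If it fails, the connected set $\Om$ contains a point $y\in\partial U$. The segment $[o,y]$ leaves $S$ at a point $z=to+(1-t)y$ with $t\geqslant\theta$. Since $\sqrt{-F}$ is concave and positive, and $F=F_0$ on $S$, we get
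$$\delta=\sqrt{-F(z)}\geqslant\theta\sqrt{-F_0(o)}.$$
This contradicts the choice of $\delta$. Theorem \ref{A} is proved.

\smallskip
\emph{The case $d\leqslant3$.}
Every form which has a type is congruent modulo $8$ to $x_1^2+\dots+x_d^2+\ell^2$. A sum of at most four squares is divisible by $8$ only if all of them are even. So such a form vanishes at no primitive integer vector, and the setting is anisotropic. By Propositions \ref{compact} and \ref{strictly}, the group $\G$ divides $\Om$, and $\Om$ is strictly convex. By the choice of $U$, the set $\Om$ is not an ellipsoid. So $\G$ is Zariski dense by Theorem \ref{divisible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Identify $\R^3$ with the chart $\{x_4=1\}$ of $\Sph^3$. Let $U$ be a bounded convex open neighbourhood of $P$ containing no integer point outside $P$. Apply Theorem \ref{B} with $E=P$, and let $C$ be the cone above $\Om$. Every integer point of $C$ satisfies $x_4\geqslant1$. Those with $x_4=1$ are exactly the integer points of $P\times\{1\}$, whose convex hull is $P\times\{1\}$.
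\end{proof}

\begin{thebibliography}{ADLM}

\bibitem[ADLM]{ADLM} J.~Audibert, S.~Douba, G.-S.~Lee and L.~Marquis, \emph{Zariski-closures of linear reflection groups}, arXiv:2504.01494.

\bibitem[BL]{BL} S.~Ballas and D.~Long, \emph{Constructing thin subgroups of $\SL(n+1,\R)$ via bending}, Algebr. Geom. Topol. 20 (2020).

\bibitem[Be1]{Be1} Y.~Benoist, \emph{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.

\bibitem[Be2]{Be2} Y.~Benoist, \emph{Convexes divisibles II}, Duke Math. J. 120 (2003).

\bibitem[Bz]{Bz} J.-P.~Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960).

\bibitem[BV]{BV} P.-L.~Blayac and G.~Viaggi, \emph{Divisible convex sets with properly embedded cones}, arXiv:2302.07177.

\bibitem[Bo]{Bo} M.~Bobb, \emph{Convex projective manifolds with a cusp of any non-diagonalizable type}, J. London Math. Soc. 100 (2019).

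\bibitem[BHC]{BHC} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

\bibitem[CC]{CC} K.~Choi and S.~Choi, \emph{The definability criterions for convex projective polyhedral reflection groups}, Geom. Dedicata 175 (2015).

\bibitem[GPS]{GPS} M.~Gromov and I.~Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES 66 (1988).

\bibitem[Is]{Is} M.~Ishida, \emph{Cusp singularities and quasi-polyhedral sets}, Adv. Stud. Pure Math. 75 (2017), 163--182.

\bibitem[JM]{JM} D.~Johnson and J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem[KV]{KV} V.~Kac and \`E.~Vinberg, \emph{Quasi-homogeneous cones}, Mat. Zametki 1 (1967).

\bibitem[Ka]{Ka} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).

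\bibitem[Ko]{Ko} J.-L.~Koszul, \emph{Vari\'et\'es localement plates et convexit\'e}, Osaka J. Math. 2 (1965).

\bibitem[Lee]{Lee} D.~H.~Lee, \emph{Zariski dense hyperbolic 3-manifold groups in $\SL(4,\Z)$}, arXiv:2611.09051.

\bibitem[LRT]{LRT} D.~Long, A.~Reid and M.~Thistlethwaite, \emph{Zariski dense surface subgroups in $\SL(3,\Z)$}, Geom. Topol. 15 (2011).

\bibitem[Ma]{Ma} L.~Marquis, \emph{Exemples de vari\'et\'es projectives strictement convexes de volume fini en dimension quelconque}, Enseign. Math. 58 (2012).

\bibitem[Mi]{Mi} J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem[Ts83]{Ts83} H.~Tsuchihashi, \emph{Higher dimensional analogues of periodic continued fractions and cusp singularities}, T\^ohoku Math. J. 35 (1983).

\bibitem[Ts18]{Ts18} H.~Tsuchihashi, \emph{Examples of four dimensional cusp singularities}, J. Math. Soc. Japan 70 (2018).

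\end{thebibliography}

\end{document}
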